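\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\n}{\mathfrak n}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Gev}{\mathcal G}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{Gevrey regularity on Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35H10, 35B65, 22E30, 17B30}

\keywords{Carnot group, sub-Laplacian, Gevrey hypoellipticity, $J$-map, corank one criterion, orbital integral}

\begin{abstract}
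We find the Gevrey threshold of every sub-Laplacian on every Carnot group. It is the largest ratio $k/j$ for which the $J$-map of a non-zero vector of the $k$-th layer annihilates a non-zero vector of the $j$-th layer. Above this number all homogeneous left-invariant hypoelliptic operators are Gevrey hypoelliptic, and below it no sub-Laplacian is. In step at least three the threshold equals the step for non-rigid groups, while for rigid groups it can be smaller and need not be an integer.
\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

Gevrey classes entered the theory of sums of squares of analytic vector fields in the early 70's. Baouendi and Goulaouic~\cite{BG} showed that H\"ormander's bracket condition does not force solutions to be analytic. Derridj and Zuily~\cite{DZ} proved that if brackets of length at most $r$ span the tangent space, then the operator is hypoelliptic in the Gevrey classes $\Gev^s$ with $s\ge r$.

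The exponent $r$ is not optimal in general. The optimal one has been computed for a number of model operators, see for example~\cite{BTa,Ch2}, and it is a long-standing problem to derive it from the symplectic geometry of the characteristic set, see~\cite{BTr}. The basic case is that of sub-Laplacians on Carnot groups. On 2-step groups satisfying M\'etivier's hypothesis (H) they are analytic hypoelliptic~\cite{Me}. Helffer~\cite{He} observed that singular solutions come from complex values of the parameters of a representation. This leads to non-linear eigenvalue problems, studied in~\cite{CHL,Ch1,HRW,PR}. Chanillo~\cite{Cha} took up the question for general Carnot groups and obtained solutions whose Gevrey order is a ratio of the degrees of two layers. His construction assumes a commutation condition, and also the existence of a solution of controlled growth to a Schr\"odinger equation, which he verified in special cases. To our knowledge, no positive result below the exponent $r$ was available for a sub-Laplacian on a group of step $r\ge3$.

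Our criterion resembles one from another regularity question. Godoy Molina, Kruglikov, Markina and Vasil'ev~\cite{GKMV} recast the corank one criterion of~\cite{DR,OW} so that the rigidity of a 2-step group is decided by the kernels of its complexified $J$-maps. We extend the $J$-maps to all layers of a stratified algebra $\n=\n_{-r}\oplus\dots\oplus\n_{-1}$, record the degrees in which kernels occur, and put
\[
s(\n)=\max\bigl\{k/j:\ J_zx=0\ \text{ for some non-zero } z\in\n_{-k},\ x\in\n_{-j}\bigr\}.
\]
We prove that \emph{every sub-Laplacian is $\Gev^s$-hypoelliptic for all $s>s(\n)$, and for no $s<s(\n)$}. The positive half holds for all homogeneous left-invariant hypoelliptic operators. We do not decide the endpoint $s=s(\n)$, which is covered by~\cite{Me} and~\cite{DZ} when $s(\n)=1$ or $s(\n)=r$.

Section~\ref{sec:setup} introduces the index $s(\n)$. In Section~\ref{sec:chains} we turn the injectivity of the $J$-maps into an inequality for covectors transported along discrete paths. Section~\ref{sec:upper} derives Gevrey regularity from this inequality by an induction on scales. Sharpness is proved in Section~\ref{sec:lower} by a determinant argument, in which the regularity estimate is used once more. Section~\ref{sec:rigid} compares the index with rigidity and gives examples. Appendix~\ref{app} contains a statement on orbital integrals needed in Section~\ref{sec:lower}.

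%%%%%%%%%%%%%%%%%%%%%%%%%

\section{$J$-maps and the Gevrey index}\label{sec:setup}

Let $\n=\n_{-r}\oplus\dots\oplus\n_{-1}$ be a real graded Lie algebra generated by $\n_{-1}$. We assume $r\ge2$, since in the Abelian case $s(\n)=1$ and our operators are elliptic. Fix a positive definite scalar product for which the layers are orthogonal, and use it to identify $\n^*$ with $\n$. We write $x_j$ for the component of $x$ in $\n_{-j}$, and $x_{\le j}$, $x_{<j}$, $x_{>j}$ for the corresponding sums.

The Carnot group $G$ is identified with $\n$ by the exponential map. It has dilations $\delta_\sigma x=\sum\sigma^jx_j$, homogeneous dimension $Q$, and a left-invariant Carnot--Carath\'eodory distance $d$, with open balls $B_R$ centered at the identity $e$. A \emph{sub-Laplacian} is an operator $L=-\sum X_a^2$, where the $X_a$ form any basis of $\n_{-1}$ and are regarded as left-invariant vector fields.

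\begin{definition}
The $J$-map of $z\in\n_{-k}$ is given by $\la J_zx,y\ra=\la z,[x,y]\ra$, $x,y\in\n$. For $1\le l\le r$ let
\[
s_l=\max\bigl\{k/j:\ k\le l,\ \ \n_{-j}\cap\ker J_z\ne0\ \text{ for some } 0\neq z\in\n_{-k}\bigr\}.
\]
The number $s(\n)=s_r$ is called the Gevrey index of $\n$.
\end{definition}

The map $J_z$ sends $\n_{-j}$ to $\n_{j-k}$ for $j<k$, and vanishes on the other layers. Thus $1=s_1\le\dots\le s_r\le r$. These numbers do not depend on the scalar product, because $J_zx=0$ has a solution $0\ne z\in\n_{-k}$ exactly when $[x,\n_{j-k}]\neq\n_{-k}$.

\begin{lemma}\label{lem:gap}
Either $s(\n)=1$ or $s(\n)\ge2$.
\end{lemma}

\begin{proof}
Suppose $s(\n)<2$. Then $\ad_x\colon\n_{-1}\to\n_{-2}$ is surjective for $0\neq x\in\n_{-1}$, so $\dim\n_{-2}<\dim\n_{-1}$. If $r\ge3$, then $J_z\colon\n_{-1}\to\n_{-2}$ has a kernel for $z\in\n_{-3}$, which is excluded. Hence $r=2$ and $s(\n)=1$.
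\end{proof}

For a covector $\xi$ put $\xi^g=\xi\circ\Ad_g$. Then $\delta_\sigma(\xi^g)=(\delta_\sigma\xi)^{\delta_{1/\sigma}g}$. The $J$-maps will enter through the following consequence of $\Ad_g=\exp\ad_g$:
\begin{equation}\label{eq:lead}
(z^g)_{k-j}=J_zg_j\qquad\text{if }\ z\in\n_{-k},\quad g_{<j}=0,\quad j<k.
\end{equation}

A function is of class $\Gev^s$ if locally $|\partial^\alpha u|\le C^{|\alpha|+1}(\alpha!)^s$, and $\Gev^s_c$ indicates compact support. An operator $P$ is \emph{$\Gev^s$-hypoelliptic} if a distribution $u$ is of class $\Gev^s$ on every open set where $Pu$ is. The letters $C,c$ denote positive constants that may change from line to line.

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Covectors along chains}\label{sec:chains}

A \emph{$\sigma$-chain} is a finite sequence $\gamma=(g^1,\dots,g^l)$ in $G$ with $d(g^a,g^{a+1})\le\sigma$. A subchain consists of consecutive terms. Given a covector $\xi$ and an exponent $s$, put
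\[
S(\gamma)=\sum_a|\delta_\sigma(\xi^{g^a})|^{1/s}.
\]
The next statement bounds $S(\gamma)$ from below independently of $\sigma$. The subdivision in its proof is modelled on Lyons' extension theorem for rough paths~\cite{Ly}.

\begin{proposition}\label{prop:chain}
Let $1\le k\le r$, $s>s_k$ and $A\ge1$. There is $c>0$ with the following property. If a $\sigma$-chain $\gamma$ contains points $g,g'$ with $d(g,g')\ge R>0$, and if $\eta=\delta_R(\xi^g)$ satisfies $|\eta|\le A|\eta_{\le k}|$, then $S(\gamma)\ge c|\eta|^{1/s}$.
\end{proposition}

\begin{proof}
We use induction on $k$. The cases that call on the induction hypothesis do not occur for $k=1$. By translation, dilation and homogeneity we can assume $g=e$, $R=1$, $\xi=\eta$ and $|\xi|=1$. If $|\xi_{<k}|\ge1/(2A)$, the induction hypothesis applies. So let $|\xi_k|\ge1/(2A)$.

We first choose constants. Put $p=k/s$ and $I=\lfloor p\rfloor<k$. For $0\ne z\in\n_{-k}$ and $j\le I$ the map $J_z$ is injective on $\n_{-j}$, since $k/j\ge s>s_k$. By the Campbell--Hausdorff formula, a product of $N$ elements $h\in\overline B_1$ with $h_{\le I}=0$ has $j$-th component $O(N^{j/(I+1)})$. As $I+1>p$, we can fix $N$ so that any product of $4N$ elements $h\in\overline B_{N^{-1/p}}$ with $h_{\le I}=0$ lies in $B_{1/2}$. By compactness there is $0<\theta<N^{-1/p}$ such that
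\begin{equation}\label{eq:prod}
h^1\cdots h^{4N}\in B_1\quad\text{whenever all }\ h^a\in\overline B_{N^{-1/p}}\ \text{ and }\ |h^a_{\le I}|\le\theta .
\end{equation}
Next, for some $c_1>0$ and all small $\varepsilon>0$,
\begin{equation}\label{eq:comp}
\begin{gathered}
h\in\overline B_1,\quad |h_{\le I}|\ge\theta,\quad \tfrac1{4A}\le|\beta_k|\le2,\quad|\beta_{>k}|\le8\varepsilon\\
\text{imply}\qquad\max\bigl\{|\beta_{<k}|,\,|(\beta^h)_{<k}|\bigr\}\ge c_1 .
\end{gathered}
\end{equation}
Otherwise a limit would give $0\ne z\in\n_{-k}$ and $h$ with $h_{\le I}\ne0$ and $(z^h)_{<k}=0$, contrary to~\eqref{eq:lead}. Fix such an $\varepsilon<1/4$, so small that $|\xi^h|\le2$ and $|(\xi^h)_k|\ge1/(4A)$ for $h\in B_{2\varepsilon}$.

If $\sigma\ge\varepsilon$, the term of $S(\gamma)$ at $e$ suffices. Otherwise replace $\gamma$ by a subchain joining $e$ to the complement of $B_\varepsilon$ inside $B_{2\varepsilon}$. Every term of $S(\gamma)$ is now at least $c\sigma^p$. Let $\gamma'$ be a subchain maximizing $(\diam\gamma')^p/S(\gamma')$, and let $\rho=\diam\gamma'\le4\varepsilon$. It is enough to show that $S(\gamma')\ge c\rho^p$. This is clear if $\sigma\ge\theta\rho$, so let $\sigma<\theta\rho$.

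Cut $\gamma'$ into at most $2N$ subchains, each of which is a single point or has $S\le S(\gamma')/N$. By maximality their diameters are at most $\rho N^{-1/p}$. If $g,g'\in\gamma'$ are at distance $\rho$, then $\delta_{1/\rho}(g^{-1}g')\notin B_1$ is a product of at most $4N$ elements
\[
h=\delta_{1/\rho}\bigl((g^a)^{-1}g^b\bigr)\in\overline B_{N^{-1/p}},\qquad g^a,g^b\in\gamma'.
\]
By~\eqref{eq:prod} one of them has $|h_{\le I}|>\theta$. We apply~\eqref{eq:comp} to
\[
\beta=\rho^{-k}\delta_\rho(\xi^{g^a}),\qquad\beta^h=\rho^{-k}\delta_\rho(\xi^{g^b}).
\]
For one of these covectors the part of degree less than $k$ has norm at least $c_1$, while the remaining part is bounded. The chain $\gamma'$ contains a point at distance at least $\rho/2$ from the corresponding point $g^a$ or $g^b$. The induction hypothesis with $R=\rho/2$ gives $S(\gamma')\ge c\rho^{k/s}$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

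\section{Gevrey regularity of homogeneous operators}\label{sec:upper}

Solutions satisfy a mean value formula whose kernel is built from a solution. Iterating the formula on a smaller scale, we will bound the Fourier transform of this kernel by its values at lower frequencies. For use in Section~\ref{sec:lower} we allow a potential, and we also treat a cone of frequencies in which the last layer plays no role.

Regard $\xi\in\n^*$ as a linear function on $G$, and let $\xi[g]$ be its differential at $g$, left translated to $e$. For $g,h\in B_6$ the map $\xi\mapsto\xi[g]^h$ preserves $\xi_r$ and changes the norm by a bounded factor. Fix $\varepsilon_0>0$ so small that $|\xi_r|\le\varepsilon_0|\xi|$ implies $|\eta|\le2|\eta_{<r}|$ for all such $\eta=\xi[g]^h$. In this section $1<\nu<s$, and we are in one of the two cases
\[
\text{(a)}\ \ s>s_r,\ \ \mathcal C=\n^*;\qquad\quad
\text{(b)}\ \ s>s_{r-1},\ \ \mathcal C=\{|\xi_r|\le\varepsilon_0|\xi|\}.
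\]

Let $\mathcal B\subset\n^\C$ be a bounded convex open set containing $\overline B_3$. Let $\mathcal U$ be the set of holomorphic functions $U$ on $\mathcal B$ that are real at real points and satisfy $\re U\ge0$. No bound on $U$ is imposed. For small $\sigma$ and $g\in B_2$ the function $U_g(x)=\sigma^2U(g\delta_\sigma x)$ belongs to $\mathcal U$ again.

Let $\Gamma>0$ be the homogeneous fundamental solution of $L$. Let $x(t)$ be the diffusion generated by $-L$ and started at $e$, and let $t_*$ be its exit time from $B_3$. Put
\[
\int E_Uf=\mathbb E\int_0^{t_*}f(x(t))\exp\Bigl(-\int_0^tU(x(t'))\,dt'\Bigr)dt .
\]
Then $|E_U|\le\Gamma$, and It\^o's formula gives $\int E_U(L+U)f=f(e)$ for $f\in C_c^\infty(B_3)$. Fix $\chi\in\Gev^\nu_c(B_{1/2})$ equal to $1$ near $e$, and define $m_U$ by $\int m_Uf=\int E_U[L,\chi]f$. Thus
\begin{equation}\label{eq:m}
m_U=\sum_{|\alpha|\le1}\partial^\alpha(\psi_\alpha E_U),
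\end{equation}
where the $\psi_\alpha\in\Gev_c^\nu(B_{1/2}\setminus\{e\})$ do not depend on $U$.

\begin{lemma}\label{lem:mean}
The following hold for small $\sigma$, uniformly in $U\in\mathcal U$.
\begin{enumerate}
\item If $g\in B_2$ and $(L+U)u=0$ on $gB_\sigma$, then
\[
u(g)=\int u(g\delta_\sigma x)\,m_{U_g}(x)\,dx .
\]
\item The function $g\mapsto\widehat m_{U_g}(\eta)$ is holomorphic and bounded by $C(1+|\eta|)$ in a fixed complex neighborhood of $\overline B_2$.
\item The functions $m_U$ form a bounded subset of $C_c^\infty(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pair $E_{U_g}$ with $(L+U_g)(\chi f)$, where $f(x)=u(g\delta_\sigma x)$. For (2), note that $\re U_g\ge0$ also for complex $g$ near $\overline B_2$. So $E_{U_g}$ depends holomorphically on $g$ and is dominated by $\Gamma$.

For (3), put $M=U(e)$. The Harnack and Cauchy inequalities give $U\ge M/C$ and $|\partial^\alpha U|\le C_\alpha M$ on $B_2$. A solution of $(L+U)u=0$ satisfies $\int\phi^2U|u|^2\le\sum\int|X_a\phi|^2|u|^2$ for real cutoffs $\phi$. Hence each shrinking of the domain improves its $L^2$ norm by a factor $C(1+M)^{-1/2}$. The subelliptic estimate for $Lu=-Uu$ bounds any interior Sobolev norm by the $L^2$ norm times a power of $1+M$. Therefore all derivatives of $E_U$ are uniformly bounded on the supports of the $\psi_\alpha$.
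\end{proof}

We will use the standard non-stationary phase estimate. Let $f$ range over a bounded subset of $\Gev_c^\nu$, and let $\Phi$ be a real polynomial of bounded degree with coefficients $O(\Lambda)$. Then
\begin{equation}\label{eq:nonstat}
\Bigl|\int fe^{i\Phi}\Bigr|\le Ce^{-c\Lambda^{1/\nu}}\qquad\text{if }\ |\nabla\Phi|\ge\Lambda\ \text{ on }\supp f .
\end{equation}
Indeed, $N$ integrations by parts give the bound $C(CN^\nu/\Lambda)^N$. Put $\omega(\eta)=\sup_{U\in\mathcal U}|\widehat m_U(\eta)|$.

\begin{lemma}\label{lem:rec}
Let $\Omega\subset B_2$ be open and $\psi\in\Gev_c^\nu(\Omega)$. There are $C,c>0$ such that for all $U\in\mathcal U$, all solutions of $(L+U)u=0$ in $\Omega$ with $|u|\le1$, and all $\xi\in\mathcal C$ with $|\xi|\ge1$,
\begin{equation}\label{eq:rec}
|\widehat{\psi u}(\xi)|\le C|\xi|^C\sup\prod_{a=1}^l\omega(\eta^a)+Ce^{-c|\xi|^{1/\nu}} .
\end{equation}
The supremum is taken over $l\le C$ and over the sequences with
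\begin{equation}\label{eq:adm}
\eta^a\in\mathcal C,\qquad c|\xi|\le|\eta^a|\le\tfrac12|\xi|,\qquad\sum_{a=1}^l|\eta^a|^{1/s}\ge2|\xi|^{1/s}.
\end{equation}
\end{lemma}

\begin{proof}
Take $\varepsilon>0$ and $\theta\in\Gev_c^\nu(\Omega)$ equal to $1$ on the $2\varepsilon$-neighborhood of $\supp\psi$. We will choose first a small $\sigma<\varepsilon$, then a large integer $n$, and then a small $\varepsilon'$, all independent of $U,u,\xi$.

Apply Lemma~\ref{lem:mean}(1), split the result according to $1=\theta+(1-\theta)$, and repeat the procedure on the first part, $n$ times in all. With $g^a=g^{a-1}\delta_\sigma x^a$ this gives
\[
(\psi u)(g^0)=\sum_{l=1}^n\int\Theta_l\,u(g^l)\prod_{a=1}^lm_{U_{g^{a-1}}}(x^a)\,dx^1\cdots dx^l .
\]
Here $\Theta_l=\psi(g^0)\theta(g^1)\cdots\theta(g^{l-1})(1-\theta(g^l))$, and the last factor is omitted for $l=n$. We also include in $\Theta_l$ a cutoff in each $x^a$ that lies in $\Gev^\nu_c(B_1)$ and equals $1$ on $B_{1/2}$.

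Take the Fourier transform of the $l$-th term, use $y=g^l$ as a variable in place of $g^0$, and expand each kernel in its Fourier integral. Up to a constant we obtain
\[
\int u(y)\iint\Theta_l\prod_a\widehat m_{U_{g^{a-1}}}(\eta^a)\;e^{i(\sum\eta^a(x^a)-\Phi(x))}\,dx\,d\eta\,dy ,
\]
where $\Phi(x)=\xi(g^0)$ is a polynomial in $x=(x^1,\dots,x^l)$ for fixed $y$.

Replacing $x^a$ by $x^a\exp(tW)$ multiplies $g^0$ on the right by $\exp(-t\Ad_{h^a}\delta_\sigma W)$, where $h^a=(g^0)^{-1}g^a$. Hence on $\supp\Theta_l$ the partial gradient $\Phi^a=\nabla_{x^a}\Phi$ satisfies
\[
|\Phi^a|\asymp\bigl|\delta_\sigma\bigl(\xi[g^0]^{h^a}\bigr)\bigr|,\qquad\Phi^a_r=-\sigma^r\xi_r,\qquad c\sigma^r|\xi|\le|\Phi^a|\le C\sigma|\xi| ,
\]
with constants independent of $\sigma$ and $n$. In case (b) we have moreover $|\Phi^a|\ge c\sigma^{r-1}|\xi|$, so $|\Phi^a_r|\le C\sigma|\Phi^a|$.

If $l<n$, the $\sigma$-chain $(h^1,\dots,h^l)$ has endpoints at distance at least $\varepsilon$. Apply Proposition~\ref{prop:chain} with $k=r$ in case (a), with $k=r-1$ in case (b), and with an exponent $s'\in(s_k,s)$. It gives $\sum|\Phi^a|^{1/s'}\ge c|\xi|^{1/s'}$, and therefore
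\[
\sum_a|\Phi^a|^{1/s}\ge c\,(C\sigma)^{1/s-1/s'}|\xi|^{1/s}\ge4|\xi|^{1/s}
\]
for small $\sigma$. For $l=n$ the same lower bound holds if $n$ is large, because $|\Phi^a|\ge c\sigma^r|\xi|$. Consequently, for small $\varepsilon'$, every $\eta$ within distance $2\varepsilon'|\xi|$ of a value of $\nabla\Phi$ on $\supp\Theta_l$ satisfies~\eqref{eq:adm}.

For each $y$ these $\eta$ fill a set of volume at most $C|\xi|^C$, and they contribute the first term of~\eqref{eq:rec}. For all other $\eta$ we have $|\eta-\nabla\Phi|\ge c(|\xi|+|\eta|)$ on $\supp\Theta_l$. By Lemma~\ref{lem:mean}(2) the amplitude divided by $(1+|\eta|)^l$ is bounded in $\Gev_c^\nu$. Now~\eqref{eq:nonstat} and integration in $\eta$ give the second term.
\end{proof}

\begin{proposition}\label{prop:decay}
In the setting of Lemma~\ref{lem:rec}, $|\widehat{\psi u}(\xi)|\le Ce^{-c|\xi|^{1/s}}$ for $\xi\in\mathcal C$, uniformly in $U$ and $u$. The same bound holds for $\omega(\xi)$.
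\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:rec} to $u=E_U$ away from $e$. By~\eqref{eq:m}, $\omega(\xi)$ is bounded by the right-hand side of~\eqref{eq:rec}, with constants $C,c$ that we now fix. For a large $\Lambda$ define $b\le1$ by $b\Lambda^{1/s}=(C+1)\log\Lambda$. We claim that
\[
\omega(\xi)\le e^{-b|\xi|^{1/s}}\qquad\text{for }\ \xi\in\mathcal C,\quad|\xi|\ge c\Lambda .
\]
For $|\xi|\le\Lambda$ this holds because $\omega$ is rapidly decreasing, by Lemma~\ref{lem:mean}(3). Let $|\xi|>\Lambda$ and assume the claim up to the norm $|\xi|/2$. Then
\[
\omega(\xi)\le C|\xi|^Ce^{-2b|\xi|^{1/s}}+Ce^{-c|\xi|^{1/\nu}}\le e^{-b|\xi|^{1/s}},
\]
since $b|\xi|^{1/s}\ge(C+1)\log|\xi|$, $\nu<s$ and $\Lambda$ is large. The claim follows by induction. Inserting it in~\eqref{eq:rec} proves the bound for an arbitrary $\psi$.
\end{proof}

\begin{theorem}\label{th:upper}
Every homogeneous left-invariant hypoelliptic differential operator $P$ on $G$ is $\Gev^s$-hypoelliptic for all $s>s(\n)$.
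\end{theorem}

\begin{proof}
By~\cite{HN}, such an operator is hypoelliptic if and only if it is injective on the smooth vectors of each non-trivial irreducible unitary representation. So $P^*P$ is hypoelliptic, and we can assume $P=P^*$. Then $P$ and $P^t=\overline P$ are both hypoelliptic, and $P^t$ has a fundamental solution $E$ that is smooth off $e$, see~\cite[Section~3.2]{FR}. Define $m$ by $\int mf=\la E,[P,\chi]f\ra$. If $P$ has degree $d$, then
\begin{equation}\label{eq:param}
u(g)=\int u(g\delta_\sigma x)\,m(x)\,dx+\sigma^d\bigl\la\chi E,(Pu)(g\delta_\sigma\,\cdot\,)\bigr\ra
\end{equation}
for smooth functions $u$, and hence for distributions.

The kernel $m\in C_c^\infty$ is a sum of derivatives of $\Gev^\nu$ cutoffs of $E$, as in~\eqref{eq:m}, and $P\overline E=0$ off $e$. The proofs of Lemma~\ref{lem:rec} and Proposition~\ref{prop:decay} in case (a) therefore apply to $P$, with the single kernel $m$ in place of the family $m_U$. They give $m\in\Gev^s$. So the first term of~\eqref{eq:param} is always of class $\Gev^s$. The second term is of class $\Gev^s$ near $g$ when $Pu$ is so on $gB_\sigma$.
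\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Sharpness for sub-Laplacians}\label{sec:lower}

Let $s(\n)>1$. Choose the least $k$ with $s_k=s(\n)$, and non-zero $z\in\n_{-k}$, $Y\in\n_{-j}$ with $J_zY=0$ and $k/j=s(\n)$. Divide $\n$ by the ideal $(z^\perp\cap\n_{-k})\oplus\n_{-k-1}\oplus\cdots$. A solution on the quotient that is not of class $\Gev^s$ lifts to such a solution on $G$. Thus we can assume that
\begin{equation}\label{eq:red}
\begin{gathered}
\n_{-r}=\R Z,\qquad J_ZY=0,\qquad s_{r-1}<r/j,\qquad r\ge2j,\\
J_Z\ \text{ is injective on }\n_{-a}\ \text{ for }a<j .
\end{gathered}
\end{equation}
The inequality $r\ge2j$ comes from Lemma~\ref{lem:gap}.

Fix a linear function $\tau$ on $\n$ that depends only on the $j$-th component and has $\tau(Y)=1$. Fix also $\phi\in C_c^\infty(\R\setminus\{0\})$ with $\phi(1)=1$. We write $\phi(t)=\int\check\phi(\zeta)e^{i\zeta t}d\zeta$. All moments of $\check\phi$ vanish.

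We use the following facts from~\cite[Chapters~2--4]{CG}. An irreducible unitary representation $\pi$ of $G$ is induced from a character $e^{i\ell}$ of $M=\exp\mathfrak m$, where $\mathfrak m$ is any polarization of $\ell\in\n^*$. For Schwartz functions $f$ the operator $\pi(f)$ is of trace class, and
\begin{equation}\label{eq:char}
\Tr\pi(f)=\int_{M\backslash G}\int_Mf(g^{-1}hg)e^{i\ell(h)}\,dh\,dg .
\end{equation}
This is a tempered distribution in $f$. It equals the integral of the Fourier transform of $f$ over the coadjoint orbit of $\ell$. The heat kernel $p_t=t^{-Q/2}p_1\circ\delta_{1/\sqrt t}$ of $L$ is a positive Schwartz function~\cite{FS}, and $\pi(p_t)=e^{-t\pi(L)}$. For $\pi(Z)=i\lambda\ne0$ put
\[
\mathcal I(\pi)=\int_0^\infty\Tr\pi\bigl(\phi(\tau)p_t\bigr)\,\frac{dt}t .
\]
This integral converges absolutely. As $t\to0$, the function $\phi(\tau)p_t$ tends to zero rapidly in the Schwartz space. For $t\ge1$ we use $\pi(Z^Nf)=(-i\lambda)^N\pi(f)$, and a given Schwartz seminorm of $\phi(\tau)Z^Np_t$ is $O(t^{C-Nr/2})$ with $C$ independent of $N$.

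\begin{lemma}\label{lem:nonzero}
There is an irreducible $\pi$ with $\pi(Z)\neq0$ and $\mathcal I(\pi)\ne0$.
\end{lemma}

\begin{proof}
Suppose not. Take $\beta$ with $\widehat\beta\in C_c^\infty(\R\setminus\{0\})$, and let $*$ denote convolution along $Z$. Since $\beta$ has Schwartz primitives of all orders, the estimates above show that $F=\int_0^\infty(\phi(\tau)p_t)*\beta\,dt/t$ converges in the Schwartz space. By assumption $F$ has zero trace in all irreducible representations. By Proposition~\ref{prop:orb} in the appendix, its integral over every adjoint orbit vanishes.

The function $K=\int_0^\infty p_t\,dt/t$ is positive, continuous off $e$ and homogeneous of degree $-Q$. Put
\[
O(c)=\int_{\Ad_GY}K(Y'+cZ)\,dY' .
\]
Choose a graded basis of $\n$ ending with $Z$. By~\cite[Section~3.1]{CG} the orbit $\Ad_GY$ is a graph over a coordinate subspace, whose Lebesgue measure gives the invariant measure. This subspace involves only the layers deeper than $\n_{-j}$, and it does not involve $Z$ because $Z\notin[Y,\n]$. Let $V\ne\n$ be its sum with $\R Z$. Then
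\[
0<\int O(c)\,dc\le C\int_V(1+d(e,x))^{-Q}dx<\infty .
\]
As $\tau=1$ on the orbit, the integral of $F$ over the orbit of $Y+cZ$ is $(O*\beta)(c)$. Hence $\widehat O$ vanishes on $\R\setminus\{0\}$, which contradicts its continuity and $\widehat O(0)>0$.
\end{proof}

Fix such a representation $\pi$ and its covector $\ell$. We include $\pi$ in a family whose parameter can be complexified, following the idea of~\cite{He}. Let
\[
\mathfrak h=\bigoplus_{a\ge j}\n_{-a},\qquad H=\exp\mathfrak h,\qquad\mathfrak a=\bigoplus_{a>r-j}\n_{-a}.
\]
By~\eqref{eq:red}, $\mathfrak a$ is an Abelian ideal on which $\tau=0$, and its orthogonal with respect to $\ell([\cdot,\cdot])$ is $\mathfrak h$. Choose a polarization $\mathfrak m\supset\mathfrak a$. Then $\mathfrak m\subset\mathfrak h$. Since $\tau([\mathfrak h,\n])=0$, it is also a polarization of $\ell+\zeta\tau$ for every real $\zeta$. For the corresponding representations $\pi_\zeta$, formula~\eqref{eq:char} gives
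\begin{equation}\label{eq:twist}
\Tr\pi_\zeta(f)=\Tr\pi(e^{i\zeta\tau}f).
\end{equation}

The space $\mathcal H$ of $\pi$ consists of the functions with $v(hg)=e^{i\ell(h)}v(g)$ for $h\in M$ and $|v|\in L^2(M\backslash G)$. The group acts by right translations. Write $g=h\cdot g_{<j}$ with $h\in H$, and put $y(g)=\tau(h)$. This is a homogeneous polynomial of degree $j$, and $y(hg)=\tau(h)+y(g)$ for $h\in H$. Multiplication by $e^{i\zeta y}$ identifies $\pi_\zeta(L)$ with the operator
\[
L(\zeta)=-\sum_a(X_a+i\zeta b_a)^2,\qquad b_a=X_ay,
\]
on $\mathcal H$. Put $N(g)=(\sum_{a<j}|g_a|^{D/a})^{1/D}$ with $D=2\cdot j!$. Then $N^D$ is a polynomial, and $N=0$ if $j=1$. The functions $N$ and $b_a$ are left $H$-invariant. By homogeneity
\begin{equation}\label{eq:y}
|b|\le C(1+N)^{j-1},\qquad|y(gh)-y(g)|\le C\bigl(N(g)+d(e,h)\bigr)^j .
\end{equation}

The restriction of $\ell^g$ to $\mathfrak a$ depends only on $g_{<j}$. For large $t$,
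\begin{equation}\label{eq:freq}
\bigl|\delta_R(\ell^g)|_{\mathfrak a}\bigr|\ge c\,tR^{r-1}\qquad\text{if }\ t\le N(g)\le2t,\quad1\le R\le t .
\end{equation}
Indeed, $t^{-r}\delta_t\ell\to\ell_r\neq0$. By~\eqref{eq:lead}, \eqref{eq:red} and compactness, the part of $\delta_t(\ell^g)|_{\mathfrak a}$ of degree less than $r$ has norm at least $ct^r$. It remains to apply $\delta_{R/t}$.

\begin{lemma}\label{lem:free}
There is an integer $q\ge4$ such that for all real $\zeta$
\[
L(\zeta)\ge c,\qquad\Tr L(\zeta)^{-q/4}\le C(1+|\zeta|)^C,\qquad\|N^{1/r}v\|\le C\|L(\zeta)v\| .
\]
\end{lemma}

\begin{proof}
For $W\in\n_{-a}$ the operator $\pi_\zeta(W)\pi_\zeta(p_t)$ is the image of a derivative of $p_t$ with $L^1$ norm $Ct^{-a/2}$. Taking $W=Z$ and $t$ large gives the first bound. By~\eqref{eq:twist}, $\Tr e^{-tL(\zeta)}\le C(1+|\zeta|)^Ct^{-C}$ for $t\le1$, which gives the second. Integration against $t^{r-1}e^{-t}dt$ shows that $\pi_\zeta(W)(1+\pi_\zeta(L))^{-r}$ is uniformly bounded. An element $W\in\mathfrak a$ acts as multiplication by $i\ell^g(W)$. So~\eqref{eq:freq} with $R=1$ yields $\|Nv\|\le C\|L(\zeta)^rv\|$, and the Heinz inequality gives the third bound.
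\end{proof}

For $j>1$ the coefficients $b_a$ are unbounded, and $L(\zeta)$ need not be a relatively compact perturbation of $L(0)$. We therefore add a distant analytic wall,
\[
U=\exp\bigl(\kappa(\rho^{-D}N^D-1)\bigr),\qquad\rho\to\infty .
\]
Fix $s$ with $s_{r-1}<s<r/j$, and $\varepsilon>0$ with $\epsilon_*=(1-\varepsilon)r/s-j>0$. Choose $\varepsilon_1,\varepsilon_2>0$ with $\varepsilon_2<\epsilon_*\varepsilon_1$ and $2(\varepsilon_2+j\varepsilon_1)<\min\{\varepsilon,1/(2rq)\}$. Put
\[
\kappa=\rho^{\varepsilon/2},\qquad\mu_0=\rho^{1/(2rq)},\qquad R_0=\rho^{\varepsilon_1}.
\]
Let $T$ be the Friedrichs extension of $L(0)+U$. Since $|b|^4\le\rho^C(1+U)$, the form of $L(\zeta)+U+\mu$ is bounded on the form domain of $T$ for all $\zeta,\mu\in\C$.

\begin{lemma}\label{lem:nozero}
Suppose that $\Gamma$ is of class $\Gev^s$ off $e$. Let $\rho$ be large, $\zeta\in\C$, $|\zeta|\le\rho^{\varepsilon_2}$, and let $\mu=0$ or $\mu\ge\mu_0$. Then $(L(\zeta)+U+\mu)v=0$ has no non-zero solution in the form domain of $T$.
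\end{lemma}

\begin{proof}
The real part of the form gives $\int(U+\mu-|\zeta|^2|b|^2)|v|^2\le0$. Hence
\[
\|v\|^2\le\int_\Sigma(1+|\zeta|^2|b|^2)|v|^2,\qquad\Sigma=\{U+\mu<1+|\zeta|^2|b|^2\}.
\]
By~\eqref{eq:y}, $\Sigma\subset\{N\le2\rho\}$, and $\Sigma$ misses $\{N\le R_0\}$ if $\mu\ge\mu_0$. On $\Sigma$ the weight is at most $\rho^C$. So it is enough to prove $\|v\|_{L^2(\Sigma)}\le e^{-\rho^c}\|v\|$. The function $u=e^{i\zeta y}v$ is a smooth solution of $(L+U+\mu)u=0$ on $G$, and $u(hg)=e^{i\ell(h)}u(g)$ for $h\in\exp\mathfrak a$.

First let $\mu=0$ and $N(g)\le R_0$. Apply~\eqref{eq:param} with $P=L$, $E=\Gamma$ and $\sigma=R_0$. The kernel $m$ is of class $\Gev^s$ by hypothesis, and $u(g\delta_\sigma x)$ oscillates along $Z$ with frequency $\lambda R_0^r$. In the second term $Lu=-Uu$, and there $U\le e^{-\kappa/2}$. Integrate along $Z$ first, and then use~\eqref{eq:y} and Minkowski's inequality. We get
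\[
\|v\|_{L^2(N\le R_0)}\le Ce^{C|\zeta|R_0^j}\bigl(e^{-cR_0^{r/s}}+R_0^2e^{-\kappa/2}\bigr)\|v\|\le e^{-\rho^c}\|v\| .
\]

Now let $t\le N(g)\le2t$, where $R_0\le t\le2\rho$. Put $R=t^{1-\varepsilon}$ and $w(x)=u(g\delta_Rx)$. For $x\in\mathcal B$ we have $|N^D(g\delta_Rx)-N^D(g)|\le CR\rho^{D-1}$, and $\kappa R/\rho\to0$. Therefore $w$ solves an equation whose potential $R^2(U(g\delta_Rx)+\mu)$ belongs to $\mathcal U$. Moreover $w(hx)=e^{i\alpha(h)}w(x)$ for $h\in\exp\mathfrak a$, where $\alpha=\delta_R(\ell^g)|_{\mathfrak a}$. By~\eqref{eq:freq},
\[
|\alpha|\ge cR^r,\qquad|\alpha(Z)|\le Ct^{-\varepsilon}|\alpha| .
\]
Take $\psi\in\Gev_c^\nu(B_1)$ with $\psi(e)=1$, and a small constant $c_2$. We bound $|\widehat{\psi w}(\xi)|$ by $\sup_{B_1}|w|$ times the following factors.
\begin{itemize}
\item If $|\xi|\le c_2|\alpha|$, integrate first along the left translations by a unit vector $W\in\mathfrak a$ with $\alpha(W)=|\alpha|$. Then~\eqref{eq:nonstat} gives $Ce^{-c|\alpha|^{1/\nu}}$.
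\item If $|\xi|>c_2|\alpha|$ and $|\xi_r|>\varepsilon_0|\xi|$, integrate first along $Z$. Then~\eqref{eq:nonstat} gives $Ce^{-c|\xi|^{1/\nu}}$.
\item For all other $\xi$, case (b) of Proposition~\ref{prop:decay} gives $Ce^{-c|\xi|^{1/s}}$.
\end{itemize}
By Fourier inversion $|w(e)|\le Ce^{-cR^{r/s}}\sup_{B_1}|w|$. By Lemma~\ref{lem:mean} the supremum is at most $C\int_{B_2}|w|$. As before, we obtain
\[
\|v\|_{L^2(t\le N\le2t)}\le C\exp\bigl(C|\zeta|t^j-ct^{j+\epsilon_*}\bigr)\|v\|\le e^{-\rho^c}\|v\| .
\]
Summation over $O(\log\rho)$ dyadic values of $t$ ends the proof.
\end{proof}

The absence of complex eigenvalues forces certain traces to vanish. This principle was used for non-linear eigenvalue problems in~\cite{CHL,HRW}. We need it in a quantitative form.

\begin{theorem}\label{th:lower}
Let $L$ be a sub-Laplacian on a Carnot group. There is a local solution of $Lu=0$ that belongs to no class $\Gev^s$ with $1\le s<s(\n)$.
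\end{theorem}

\begin{proof}
After the reduction~\eqref{eq:red} we show that $\Gamma$, restricted to $G\setminus\{e\}$, is such a solution. Suppose that it is of class $\Gev^s$ with $s<r/j$. Enlarging $s$, we can assume $s>s_{r-1}$, so that Lemma~\ref{lem:nozero} applies. Define $B$ through the forms by
\[
1+B(\zeta,\mu)=T^{-1/2}(L(\zeta)+U+\mu)T^{-1/2},\qquad0\le\mu\le q\mu_0 .
\]
By Lemma~\ref{lem:free} and the min-max principle, $T^{-1/2}$ is bounded in the Schatten class $\mathcal S_{q/2}$. Also $\||b|^2T^{-1/2}\|\le\rho^C$. Hence $b_aT^{-1/2}$ has norm at most $\rho^C$ in $\mathcal S_q$. Since $\|X_aT^{-1/2}\|\le1$, it follows that $B$ is a polynomial with values in $\mathcal S_q$, of norm at most $\rho^C(1+|\zeta|)^2$.

The regularized determinant $\Delta(\zeta,\mu)=\det_q(1+B(\zeta,\mu))$ is entire in $\zeta$, vanishes exactly when $1+B$ has a kernel, and satisfies $\log|\Delta|\le C\|B\|_{\mathcal S_q}^q$, see~\cite[Chapter~9]{Si}. For real $\zeta$ we have
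\[
T\le2(L(\zeta)+U)+2\zeta^2|b|^2\le\rho^C(1+\zeta^2)(L(\zeta)+U).
\]
So $1+B\ge\rho^{-C}(1+\zeta^2)^{-1}$, and therefore $\Delta>0$ and $|\log\Delta|\le\rho^C(1+|\zeta|)^C$ on the real line.

Let $\mu\in\{0,\mu_0,\dots,q\mu_0\}$. By Lemma~\ref{lem:nozero}, $\log\Delta$ is holomorphic for $|\zeta|\le\rho^{\varepsilon_2}$. By the Borel--Carath\'eodory inequality it is $O(\rho^C)$ on the disc of half that radius. Together with the bound on the real line, this shows that for large $n$ and all real $\zeta$ the function $\log\Delta$ differs from its Taylor polynomial of degree $n-1$ by at most $C_n\rho^C(|\zeta|\rho^{-\varepsilon_2})^n$, with $C$ independent of $n$. The moments of $\check\phi$ vanish, so
\begin{equation}\label{eq:zero}
\int\check\phi(\zeta)\log\Delta(\zeta,\mu)\,d\zeta\to0\qquad\text{as }\rho\to\infty .
\end{equation}

For real $\zeta$ we have
\[
\partial_\mu^q\log\Delta=(-1)^{q-1}(q-1)!\,\Tr(L(\zeta)+U+\mu)^{-q}.
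\]
This follows by finite rank approximation, because the regularizing terms have degree less than $q$ in $\mu$. Hence the $q$-th difference of $\log\Delta$ at $\mu=0$ with step $\mu_0$ equals $(-1)^{q-1}F_U(\zeta)$, where
\[
F_U(\zeta)=\int_0^\infty(1-e^{-t\mu_0})^q\,\Tr e^{-t(L(\zeta)+U)}\,\frac{dt}t .
\]
By~\eqref{eq:zero}, $\int\check\phi F_U\to0$.

It remains to remove the wall. Let $\theta$ be a fixed smooth function of $N/\rho$, equal to $1$ for $N\le\rho/4$ and to $0$ for $N\ge\rho/2$. For $f\in\mathcal H$ put $v=L(\zeta)^{-1}f$, and use $\theta v$ as a test function in the variational formula for $\la f,(L(\zeta)+U)^{-1}f\ra$. The form of $L(\zeta)$ at $\theta v$ equals $\re\la f,\theta^2v\ra+\sum\|(X_a\theta)v\|^2$. By Lemma~\ref{lem:free},
\begin{align*}
0&\le\bigl\la f,\bigl(L(\zeta)^{-1}-(L(\zeta)+U)^{-1}\bigr)f\bigr\ra\\
&\le\re\la f,(1-\theta)^2v\ra+(C\rho^{-2}+e^{-\kappa/2})\|v\|^2\le C\rho^{-1/r}\|f\|^2 .
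\end{align*}
So the ordered eigenvalues of the two inverses differ by at most $C\rho^{-1/r}$. Let $F_0$ be defined as $F_U$, without the potential. Using $1-e^{-t\mu_0}\le t\mu_0$, we find
\begin{align*}
0\le F_0-F_U&\le C\mu_0^q\bigl(\Tr L(\zeta)^{-q}-\Tr(L(\zeta)+U)^{-q}\bigr)\\
&\le C\rho^{-1/(2r)}(1+|\zeta|)^C .
\end{align*}
Thus $\int\check\phi F_0\to0$. On the other hand, \eqref{eq:twist} and dominated convergence give
\[
\int\check\phi F_0=\int_0^\infty(1-e^{-t\mu_0})^q\,\Tr\pi\bigl(\phi(\tau)p_t\bigr)\,\frac{dt}t\longrightarrow\mathcal I(\pi)\ne0 .
\]
This contradiction proves the theorem.
\end{proof}

Theorems~\ref{th:upper} and~\ref{th:lower} combine into the result announced in the introduction.

\begin{corollary}\label{cor:main}
A sub-Laplacian on a Carnot group is $\Gev^s$-hypoelliptic if $s>s(\n)$, and is not if $1\le s<s(\n)$. In particular, its Gevrey threshold is rational and does not depend on the sub-Riemannian metric.
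\end{corollary}

\begin{remark}
{\rm The proof of Lemma~\ref{lem:rec} needs the gain $\sigma^{1/s-1/s'}$, so it says nothing at $s=s(\n)$. This single value remains undecided when $1<s(\n)<r$.}
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Digression: Gevrey index vs.\ rigidity}\label{sec:rigid}

The algebra $\n$ is called rigid if its Tanaka prolongation is finite dimensional. By the corank one criterion~\cite{DR,OW}, rigidity fails exactly when $\ad_x$ has rank at most one on $\n^\C$ for some non-zero $x\in\n_{-1}^\C$. In step at least three, only rigid groups can improve on the exponent of Derridj and Zuily.

\begin{proposition}
If $r\ge3$ and $\n$ is not rigid, then $s(\n)=r$.
\end{proposition}

\begin{proof}
Take $x$ as in the criterion. Either $x$ is central, or the image of $\ad_x$ is the line $[x,\n_{-1}^\C]\subset\n_{-2}^\C$. In both cases the real and imaginary parts of $x$ commute with $\n_{1-r}$. So they lie in $\ker J_z$ for all $z\in\n_{-r}$.
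\end{proof}

Such an improvement does occur in every step, and fractional thresholds appear from step five on.

\begin{proposition}
For every $r\ge3$ there is a stratified algebra of step $r$ with $s(\n)=\max\{2,r/2\}$.
\end{proposition}

\begin{proof}
Put $n=(r-1)^2$ and $n'=(r-1)(r-2)$. Let $\mathcal P_d$ be the space of real polynomials in $t$ of degree at most $dn$, and let $e_a$ be the functional that takes the coefficient of $t^a$. An element of $\mathcal P_1$ maps $\mathcal P_d^*$ to $\mathcal P_{d-1}^*$ by transposed multiplication, so that $t^ae_b=e_{b-a}$. Define $\varphi\colon\mathcal P_1\to\mathcal P_{r-1}^*$ by $\varphi(t^a)=0$ for $a\le n'$ and $\varphi(t^{n'+b})=e_{bn'}$ for $1\le b\le r-1$.

Let $\n_{-1}=\mathcal P_1$ and $\n_{-k}=\mathcal P_{r-k}^*$ for $2\le k\le r$. For $x,x'\in\n_{-1}$ and $w,w'$ in the deeper layers put
\[
[x,x']=x\varphi(x')-x'\varphi(x),\qquad[x,w]=xw,\qquad[w,w']=0 .
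\]
The Jacobi identity holds because multiplication is commutative. The brackets $[t^a,t^{n'+b}]=e_{bn'-a}$, $a\le n'$, span $\n_{-2}$, since $(r-1)n'=(r-2)n$. It follows that $\n_{-1}$ generates $\n$.

For $k\ge3$, $z\in\n_{-k}^*=\mathcal P_{r-k}$ and $x\in\n_{-1}$, the element $J_zx$ is the product of the polynomials $x$ and $z$. So kernels meet $\n_{-1}$ only for $k\le2$, and $s(\n)\le\max\{2,r/2\}$. The proof of Lemma~\ref{lem:gap} gives $s(\n)\ge2$. Finally, for $r\ge4$ we have $\n_{-2}\subset\ker J_z$ for $z\in\n_{-r}$, so $s(\n)\ge r/2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

\appendix

\section{Fourier transform and orbital integrals}\label{app}

The following statement is a nilpotent counterpart of Kazhdan's density theorem~\cite{Ka}. We include a proof for lack of a reference. For a unipotent action the stabilizers are connected and the orbits carry tempered invariant measures~\cite[Section~3.1]{CG}.

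\begin{proposition}\label{prop:orb}
Let $G$ act unipotently on a real vector space $V$, and let $f$ be a Schwartz function on $V$. If the Fourier transform of $f$ has zero integral over every orbit in $V^*$, then $f$ has zero integral over every orbit in $V$.
\end{proposition}

\begin{proof}
Take a complete invariant flag $0=V_0\subset\dots\subset V_n=V$ and put
\[
f_k(v,\xi)=\int_{V_k}f(v+w)e^{i\xi(v+w)}\,dw .
\]
For $w\in V_k$ and $\eta\in V_k^\perp$ we have $f_k(v+w,\xi+\eta)=e^{i\eta(v)}f_k(v,\xi)$. So $|f_k|$ is a rapidly decreasing function on $M_k=V/V_k\times V^*/V_k^\perp$. Call $(v,\xi)$ \emph{$k$-admissible} if $(g\xi-\xi)(v)=0$ for all $g$ in the stabilizer of its class in $M_k$. Then $f_k(gv,g\xi)$ is a function on the orbit of this class, and we denote its integral by $I_k(v,\xi)$. For $k=0$ and $k=n$ all pairs are admissible. The hypothesis says that $I_n=0$, and the conclusion that $I_0=0$. We show that $I_{k+1}=0$ implies $I_k=0$.

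Write $V_{k+1}=V_k\oplus\R u$, and take $u^*\in V_k^\perp$ with $u^*(u)=1$. Let $(v,\xi)$ be $k$-admissible, and let $S$ be the stabilizer of its class in $V/V_{k+1}\times V^*/V_k^\perp$. For $h\in S$ define $a,b,c$ by
\[
hv\equiv v+a(h)u\!\!\mod V_k,\qquad b(h)=(h\xi-\xi)(u),\qquad c(h)=(h\xi-\xi)(v).
\]
The stabilizer of $(v,\xi)$ in $M_k$ is $\ker a$, so $c=0$ on $\ker a$. The stabilizer of $(v,\xi+yu^*)$ in $M_{k+1}$ is $\ker b$, and this pair is $(k+1)$-admissible if $c=ya$ on $\ker b$. The functions $\varphi_g(x)=f_k(g(v+xu),g\xi)$ on $\R$ satisfy
\begin{align}
\varphi_{gh}(x)&=e^{i(c(h)+b(h)(x+a(h)))}\varphi_g(x+a(h)),\label{eq:heis}\\
f_{k+1}\bigl(gv,g(\xi+yu^*)\bigr)&=e^{iyu^*(v)}\int e^{ixy}\varphi_g(x)\,dx .\notag
\end{align}
The functions $a,b$ are additive, and $c(hh')=c(h)+c(h')-a(h)b(h')$. Thus $(a,b,c)$ is a homomorphism from $S$ to the Heisenberg group. Its image is connected and does not contain the center, so it has dimension $0$ or $1$.

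In the first case the pairs $(v,\xi+yu^*)$ are admissible for all $y$. The continuous integrable function $x\mapsto\int_{G/S}\varphi_g(x)\,dg$ then has zero Fourier transform. Its value $I_k(v,\xi)$ at $x=0$ therefore vanishes.

In the second case let $(a_0,b_0,c_0)$ generate the image, so that $(a_0,b_0)\ne0$. Put $y=c_0/a_0$ if $b_0=0$, and $y=0$ otherwise. Then $(v,\xi+yu^*)$ is $(k+1)$-admissible. Integrating first over $S/\ker a$ and $S/\ker b$ respectively, we obtain
\[
I_k(v,\xi)=\int_{G/S}\Lambda_1(\varphi_g)\,dg,\qquad I_{k+1}(v,\xi+yu^*)=\int_{G/S}\Lambda_2(\varphi_g)\,dg .
\]
Here $\Lambda_1(\varphi)$ is either a value of $\varphi$ or its integral against a function of modulus one, and $\Lambda_2(\varphi)$ is of the same form for $\widehat\varphi$. Both are non-zero distributions invariant under~\eqref{eq:heis}. So they annihilate the range of $a_0\partial_x+i(b_0x+c_0)$. Such distributions form a one-dimensional space. Hence $\Lambda_1$ is a multiple of $\Lambda_2$, and $I_k(v,\xi)=0$.
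\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
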